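\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pn}{\mathbb P(\C^{n+1})}
\newcommand{\hd}{\mathcal H_{(d)}}
\newcommand{\CD}{\mathcal D}
\newcommand{\Os}{O^*}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Prob}{\operatorname{Prob}}

\title{Volume-preserving continuation and complexity for the solution of polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smale's 17th problem concerns the average cost of approximating a zero of $n$ complex polynomials of degree at most $D$, given by $N$ coefficients. Armentano, Beltr\'an, B\"urgisser, Cucker and Shub~\cite{ABBCS} showed that $O(D^{3/2}nN^{1/2})$ continuation steps suffice. Lairez~\cite{L20} lowered this to $O(n^4D^2)$ steps and $O(n^6D^4N)$ operations. We improve on both. Theorem~\ref{thm:1} gives a randomized algorithm with $O(\sqrt n\log^{5/2}(nD))$ steps and $O(\sqrt n\,N\log^{9/2}(nD))$ operations on average. Theorem~\ref{thm:2} replaces the factor $\sqrt n$ in the cost by $n^{O(1/D)}$, at the price of further logarithms. For $D\ge\log n$ the cost is thus $N$ times a power of $\log(nD)$. The output is always certified.
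\end{abstract}

\section{Introduction}

A continuation method deforms a system with a known zero into the system to be solved, and follows the zero in small steps. Its complexity depends on the path and on the norm that decides which steps are small. In this paper we change both.

Let $\hd$ be the space of systems $f=(f_1,\dots,f_n)$ of complex forms in $X_0,\dots,X_n$, of degrees $2\le d_1\le\dots\le d_n=D$. Its dimension is
\[
N=\sum_{i=1}^n\binom{n+d_i}{n}\ \ge\ n^3/2 .
\]
It carries the unitarily invariant Weyl norm, for which the monomials are orthogonal and $\|X^\alpha\|^2=\alpha_0!\cdots\alpha_n!/|\alpha|!$. A \emph{Gaussian} vector, matrix or form has density proportional to $\exp(-\|\cdot\|^2)$. Averages are taken over a Gaussian input and the random draws of the algorithm. The cost counts arithmetic operations, comparisons, evaluations of elementary functions and Gaussian draws.

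The projective Newton operator is $N_f(x)=x-(Df(x)|_{x^\perp})^{-1}f(x)$. A point is an \emph{approximate zero} if its iterates converge to a zero quadratically from the first iteration on. Smale~\cite{Smale} asked whether one can be found in average polynomial time.

Beltr\'an and Pardo~\cite{BP} gave a randomized algorithm with $O(D^{3/2}nN)$ steps, each of cost $O(N)$. Deterministic algorithms are due to B\"urgisser and Cucker~\cite{BC} and, with polynomial cost, to Lairez~\cite{L17}. Armentano et al.~\cite{ABBCS} averaged over the direction of the path and obtained $O(D^{3/2}nN^{1/2})$ steps. Lairez~\cite{L20} then moved the equations by unitary transformations, and obtained $O(n^4D^2)$ steps and $O(n^6D^4N)$ operations. The later papers~\cite{BCL,JLR} extend his method to structured inputs. To our knowledge, the bounds of~\cite{ABBCS,L20} are the best available for general $n$ and $D$.

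Our first main result is the following.

\begin{theorem}[Randomized algorithm]\label{thm:1}
There is a randomized algorithm which, on a Gaussian input $f\in\hd$, halts almost surely, and whose output is always an approximate zero of $f$. On average it performs
\[
O\big(\sqrt n\,\log^{5/2}(nD)\big)\ \text{ continuation steps and }\ O\big(\sqrt n\,N\log^{9/2}(nD)\big)\ \text{ operations.}
\]
The implied constants are universal.
\end{theorem}

In Section~\ref{sec:3} we show that a variant has average cost $O(n^{C/D}N\log^8(nD))$.

\begin{remark}
For quadratic systems the cost is $O(n^{7/2}\log^{9/2}n)$, against $O(n^{11/2})$ in~\cite{ABBCS} and $O(n^9)$ in~\cite{L20}. For all degree patterns it is $O(N^{7/6}\log^{9/2}N)$. Our steps use Taylor polynomials of logarithmic order, and the operation counts include this. We do not know whether the factor $\sqrt n$ can be removed when $D$ is bounded.
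\end{remark}

The algorithm rests on three ideas.
\begin{enumerate}
\item The equations are imposed in blocks, so that most intermediate systems are underdetermined. On these we move with the velocity of least norm. This preserves volume, so the distribution of the current point stays known.
\item Errors are measured in norms weighted by the square roots of the singular values of the Jacobian. On a zero set of dimension $k-1$ and with degrees near $d$, this allows steps of length $\sqrt{k/(nd)}$, up to logarithms.
\item Numerical errors could destroy our knowledge of the distribution. A small random perturbation after each step prevents this.
\end{enumerate}

Several ingredients come from earlier work. The sampling of start equations adapts that of~\cite{BP}, and averaging over the direction of the path is the idea of~\cite{ABBCS}. The use of higher derivatives in place of the Weyl norm follows~\cite{L20}, and sup norms were used for this purpose in~\cite{CET}. That the motion of least norm preserves volume is a form of the classical symplectic parallel transport; see~\cite{ACL} for hypersurfaces. Imposing equations successively is the principle of regeneration~\cite{HSW}, and the good conditioning of underdetermined random systems is exploited over the reals in~\cite{MS}. High-order predictors appear in~\cite{TVV,GL}, and restarts with a final validation in~\cite{BCL}.

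\section{Proof of Theorem~\ref{thm:1}}

\subsection{Preliminaries}

The algorithm makes successive \emph{attempts} with budgets $B=1,2,4,\dots$. An attempt uses the parameters
\[
P=P_0nDB,\qquad K=\lceil14\log P\rceil,\qquad \lambda=P^{-a},\qquad p=\lceil2a\log_2P\rceil,
\]
and a damping factor $r\in[1/P,1]$, which equals $1$ until Section~\ref{sec:3}. Three universal constants are fixed in this order: a small $c>0$, a large $a$, and a large $P_0$. In this section $C$ denotes constants independent of all three. We write $\Os(x)$ for a quantity bounded by $P^Cx$.

Points of $\Pn$ are represented by unit vectors, and $dz$ is the uniform probability measure. The distance is the sine of the angle, so a ball of radius $\rho$ has measure $\rho^{2n}$.

We work with systems $F=(F_1,\dots,F_m)$ of $m\le n$ forms of degrees $1\le e_i\le D$, and put
\[
k=n+1-m,\quad d=\max_ie_i,\quad \Delta=\diag(\sqrt{e_i}),\quad A=\Delta^{-1}DF(z)|_{z^\perp}.
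\]
For a unit vector $z$ and $y\in z^\perp$, write
\begin{equation}\label{eq:exp}
F_i(z+y)=\sum_{j=0}^{e_i}\binom{e_i}{j}^{1/2}F_{ij}(y),
\end{equation}
with $F_{ij}$ a form of degree $j$. The $F_{i1}$ are the rows of $A$. By unitary invariance, if $F$ is Gaussian then the $F_{ij}$ are independent Gaussian forms on $z^\perp$.

Let $\gamma$ denote the Gaussian measure. The \emph{reference law} of $(F,z)$ is $w(F,z)\,d\gamma(F)\,dz$, where
\[
w(F,z)=\frac{(n-m)!}{n!}\,\det(AA^*)\,\lambda^{-2m}\exp\big(-(\lambda^{-2}-1)\|F(z)\|^2\big),
\]
and $w=1$ for $m=0$. Under this law and given $z$, the following are independent: the Gaussian vector $F(z)/\lambda$, the Gaussian forms $F_{ij}$ with $j\ge2$, and the matrix $A$, whose density is proportional to $\det(AA^*)\exp(-\|A\|_F^2)$. The law of $A$ is invariant under left multiplication by unitary matrices. Comparing Wishart densities shows that $A$ has the singular values of a Gaussian $m\times(n+1)$ matrix.

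For $m=n$, the \emph{standard law} is that of a Gaussian $F$ and a uniformly chosen zero $z$. By the double fibration formula it has the same description, except that $F(z)=0$ (see~\cite{BP} or~\cite[Chapter~17]{Cond}).

\begin{lemma}\label{lem:ext}
Let $m<n$, let $A$ be onto, and fix a degree $e$. The ratio $w((F,g),z)/w(F,z)$ is a probability density with respect to $\gamma$ on the forms $g$ of degree $e$. It can be sampled as $g=W+\langle\cdot,z\rangle^{e-1}\ell$, with $W$ Gaussian and $\ell$ linear. On the unit sphere, $|g|\le2\max|W|+\sqrt D\,|\xi|$ for a Gaussian number $\xi$.
\end{lemma}

\begin{proof}
Let $\omega\in\C^{n-m}$ be the component of the new row orthogonal to the rows of $A$. The new row multiplies $\det(AA^*)$ by $\|\omega\|^2$, whose Gaussian mean is $n-m$. This gives the first claim. To sample, draw $W$ and $\xi$. In the expansion~\eqref{eq:exp} of $W$, multiply the constant term by $\lambda$ and stretch $\omega$ to squared length $\|\omega\|^2+|\xi|^2$. The stretch changes $\omega$ by at most $|\xi|$.
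\end{proof}

We need two Gaussian estimates. The first is proved as in~\cite{CD}.

\begin{lemma}\label{lem:sv}
Let $\sigma_0\le\dots\le\sigma_{m-1}$ be the singular values of a Gaussian $m\times(n+1)$ matrix. With probability $1-O(\mathrm e^{-K})$, we have $\sigma_j\ge(k+j)/(11\sqrt n)$ whenever $k+j\ge K$.
\end{lemma}

\begin{proof}
The ordered squared singular values have density
\[
Z_{m,k}^{-1}\prod_ix_i^k\mathrm e^{-x_i}\prod_{i<j}(x_i-x_j)^2,\qquad Z_{m,k}=\prod_{i=1}^m(m+k-i)!\,(m-i)!.
\]
If $x$ is the smallest one, then $(x_i-x)^2\le x_i^2$. So its density is at most
\[
x^k\,\frac{Z_{m-1,k+2}}{Z_{m,k}}=\frac{x^k\,(n+1)!}{(m-1)!\,k!\,(k+1)!}.
\]
Hence $\Prob\{\sigma_0^2\le x\}\le((n+1)x)^{k+1}/((k+1)!)^2$. As $\mathrm e^2\sqrt2<11$, this gives $\Prob\{\sigma_0\le k/(11\sqrt n)\}\le\mathrm e^{-2k}$. By interlacing, $\sigma_j$ is at least the smallest singular value of the matrix with $j$ rows deleted. Apply the bound to that matrix and sum over $j$.
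\end{proof}

\begin{lemma}\label{lem:sup}
Let $G$ be a vector of independent Gaussian forms of degree $j$, and let $U,V$ be matrices of operator norm at most $1$. With probability at least $1-\exp(-x^2)$,
\[
\sup_{\|u\|\le1}\|UG(Vu)\|\le\sqrt2\,\big(j\|V\|_F+\|U\|_F\big)+x .
\]
\end{lemma}

\begin{proof}
Each $G_i(y)$ can be realized as the contraction of $y^{\otimes j}$ with a tensor of independent Gaussian entries. Consider the process $\re\langle UG(Vu),\omega\rangle$ on the product of the unit balls. Its variance is at most $1/2$, and its increments have variance at most $j^2\|V(u-u')\|^2+\|U^*(\omega-\omega')\|^2$. The latter is the increment variance of $\sqrt2\re(j\langle\xi,Vu\rangle+\langle\xi',U^*\omega\rangle)$, for independent Gaussian vectors $\xi,\xi'$. The Sudakov--Fernique inequality bounds the expected supremum, and Gaussian concentration gives the tail~\cite{V}.
\end{proof}

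Call a form \emph{bounded} if its modulus is at most $P/2$ on the unit sphere. By Lemma~\ref{lem:sup}, a Gaussian form, or a form drawn by Lemma~\ref{lem:ext}, is bounded with probability $1-O(P^{-14})$. By Cauchy's estimates, the first two derivatives of a bounded form are $\Os(1)$ wherever $\|x\|\le1+C/d$.

Given a path of systems $F_t$, put $H_t=\partial_tF_t$. We follow the flow
\begin{equation}\label{eq:flow}
\dot x=-J^*(JJ^*)^{-1}H_t(x),\qquad J=DF_t(x),
\end{equation}
on the part of $\C^{n+1}$ where $J$ is onto. The field is homogeneous of degree one in $x$, so the flow descends to $\Pn$.

\begin{lemma}\label{lem:vol}
The flow~\eqref{eq:flow} preserves the value $F_t(x)$ and the measure $\det(JJ^*)\,dx$.
\end{lemma}

\begin{proof}
The first claim follows by differentiation. Let $v$ be the field and $J^\dagger=J^*(JJ^*)^{-1}$. Since $J^*$ is antiholomorphic, the holomorphic derivative of $v$ is
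\[
\partial v=-J^\dagger\big(D^2F_t(x)(v,\cdot)+DH_t(x)\big)=-J^\dagger\dot J,
\]
where $\dot J$ is the derivative along the flow. The real divergence of $v$ is therefore $-2\re\tr(J^\dagger\dot J)=-\frac d{dt}\log\det(JJ^*)$.
\end{proof}

\subsection{Average weighted condition numbers}

In all our homotopies some equations are fixed and the others move as $g_i\cos t+f_i\sin t$, for $0\le t\le\pi/2$. At most $k$ equations move, and they have degree at least $d/2$. Moreover, either $k\ge K$ (the \emph{wide} case) or $k=1$ (the \emph{square} case). If all the forms are independent Gaussians, then $F_t$ is Gaussian, and the nonzero components of $H_t$ are Gaussian and independent of $F_t$.

Fix $t$ and $z$, and write $F=F_t$, $H=H_t$. Define
\[
\eta=k/\sqrt n,\qquad U=(\mathrm{Id}+AA^*/\eta^2)^{-1/4},\qquad V=(\mathrm{Id}+A^*A/\eta^2)^{-1/4}.
\]
The weights $U,V$ have norm at most $1$, and are used only in the analysis. Put $\chi=12$ in the wide case and $\chi=(1+\|A^{-1}\|_F^2/n)^{1/2}$ in the square case. For $y\in z^\perp$ let
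\[
\varphi(y)=\Delta^{-1}F(z+y),\qquad\psi(y)=\Delta^{-1}H(z+y).
\]
We say that $z$ is \emph{good} at time $t$ if the following hold, with a suitable universal constant $C_0$:
\begin{itemize}
\item[(a)] $\|F(z)\|\le P\lambda$;
\item[(b)] $(1+\eta^2/\sigma_{\min}(A)^2)^{1/2}\le\chi\le P^4$;
\item[(c)] for $u\in z^\perp$ with $\|u\|\le1$, and $y=Vu/\sqrt d$,
\[
\|U(D\varphi(y)-A)V\|\le C_0\sqrt{kK}\,\|u\|,\qquad\|UD\psi(y)V\|\le C_0\sqrt{kK};
\]
\item[(d)] $\sqrt d\,\|U\psi(0)\|\le C_0K\eta$.
\end{itemize}

\begin{proposition}\label{prop:good}
Let $(F,z)$ have the reference law or the standard law, and let the moving components of $H$ be Gaussian and independent of $(F,z)$. Then $z$ is good with probability $1-O(P^{-14})$. In the square case, $\E\chi^{7/2}=O(1)$.
\end{proposition}

\begin{proof}
Condition (a) is a Gaussian tail bound. In the wide case (b) follows from Lemma~\ref{lem:sv}. In the square case, $\|A^{-1}\|_F^2$ has the law of $\sum_{i=1}^n1/\Gamma_i$. Here $\Gamma_i$ is the squared distance from the $i$th row of a Gaussian $n\times(n+1)$ matrix to the span of the other rows. It has density $x\mathrm e^{-x}$, so $\E\Gamma_i^{-7/4}<\infty$. Minkowski's inequality gives $\E\chi^{7/2}=O(1)$, and Markov's inequality gives (b).

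On the event of Lemma~\ref{lem:sv},
\begin{equation}\label{eq:frob}
\|U\|_F^2\le\|V\|_F^2\le k+K+\sum_{j<m}\frac{11k}{k+j}\le CkK .
\end{equation}
Condition on such an $A$. By~\eqref{eq:exp}, the term of degree $j\ge2$ of the map $u\mapsto\sqrt d\,U\varphi(Vu/\sqrt d)$ is $R_j(u)=U\diag(a_{ij})_i\,G(Vu)$, where $G$ is Gaussian of degree $j$ and
\[
a_{ij}=\binom{e_i}j^{1/2}e_i^{-1/2}d^{(1-j)/2}\le1/\sqrt{j!}.
\]
Apply Lemma~\ref{lem:sup} with $x=j\sqrt K$. With probability $1-O(\mathrm e^{-K})$, for all $j$ we have $\|R_j\|\le Cj\sqrt{kK/j!}$ on the unit ball. Cauchy's estimate then gives
\[
\|DR_j(u)\|\le Cj^2\sqrt{kK/j!}\;\|u\|^{j-1}.
\]
Summing over $j\ge2$ proves the first bound in (c). The same argument for $\psi$, with $j\ge1$, proves the second.

The vector $h=\sqrt d\,\psi(0)$ has at most $k$ nonzero entries, independent and normal with variance at most $2$. So $\|h\|\le C\sqrt{kK}$ with probability $1-O(\mathrm e^{-K})$. By left invariance of $A$, the norm $\|Uh\|$ has the law of $\|h\|\,\|U\omega\|$, with $\omega$ independent and uniform on the unit sphere of $\C^m$. By~\eqref{eq:frob} and concentration on the sphere,
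\[
\|U\omega\|\le\min\big(1,C\sqrt{kK/m}\big)
\]
with probability $1-O(\mathrm e^{-K})$. Either $m\ge n/2$ or $k\ge n/2$, so this is at most $C\sqrt{kK/n}$. Hence (d) holds.
\end{proof}

\subsection{The length of a step}

Define a radius and a step length by
\begin{equation}\label{eq:tau}
\varrho=\frac{cr}{\chi}\sqrt{\frac k{nK}},\qquad
\tau=\frac{c\varrho}{\chi K}=\frac{\tau_0}{\chi^2},\qquad
\tau_0=c^2r\sqrt{\frac kn}\,K^{-3/2}.
\end{equation}
At a good point, $\tau\ge P^{-10}$. Let $\Omega=\{z+y: y\in z^\perp,\ \|y\|\le2\varrho/\sqrt d\}$.

A \emph{Taylor step} of length $s$ evaluates at $s$ the Taylor polynomial of degree $p$ of the solution of~\eqref{eq:flow}.

\begin{proposition}\label{prop:step}
Assume that the forms defining the homotopy are bounded and that $z$ is good at time $t$. Let $x(s)$ be the solution of~\eqref{eq:flow} at time $t+s$, with $x(0)=z$.
\begin{enumerate}
\item[\rm(i)] The solution exists for $0\le s\le\tau/2$ and stays within projective distance $\varrho/\sqrt d$ of $z$. Along it, $\|x\|^d=O(1)$ and $\|(JJ^*)^{-1}\|=\Os(1)$.
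\item[\rm(ii)] Let $\lambda^2\le\varepsilon=\Os(\lambda)$. Move $z$ by at most $\varepsilon$, and replace the forms by forms of the same degrees which differ from them by at most $\varepsilon$ on $\Omega$. Then a Taylor step of length $s\le\tau/2$ with the new data gives $x(s)$ up to an error $\Os(\varepsilon)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Multiply the perturbation of the data by a complex parameter $\theta$, with $|\theta|\le R=P^{-\beta}/\varepsilon$. Here $\beta$ is a large constant independent of $a$, and $a$ is so large that $R\ge2$ and $P\lambda\le P^{-\beta}$. Call a quantity \emph{negligible} if it is at most $P^{C-\beta}$ with $C$ independent of $\beta$. The bounds to which such quantities are added below are all at least $P^{-C}$, so they are absorbed once $\beta$ is large.

We continue the solution $x(s,\theta)$ to complex $s$ and $\theta$. To do so, replace $J^*$ in~\eqref{eq:flow} by the adjoint of the Jacobian at $x'=x(\bar s,\bar\theta)$, for the parameters $(\bar s,\bar\theta)$. This yields a holomorphic differential equation for the pair $(x,\overline{x'})$, and the value of the system at $x$ is still conserved. Write
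\[
x=\alpha(z+y),\qquad y=Vu/\sqrt d,\qquad u\in z^\perp,
\]
and mark with a prime the objects attached to $x'$. We bound the velocity as long as $|s|\le\tau$ and both points lie in the region
\begin{equation}\label{eq:region}
\|u\|\le\varrho,\qquad|\log\alpha|\le1/d .
\end{equation}

The system at time $t+s$ is $G=F+H\tan s$, perturbed as above, with its moving rows multiplied by $\cos s$. By conservation, (a) and~\eqref{eq:region}, the value $G(z+y)$ is negligible. After rescaling rows, $\dot x=\alpha v$, where
\begin{equation}\label{eq:kkt}
(\eta/\chi)\,v+L'^*\xi=0,\qquad Lv=-h .
\end{equation}
Here $\xi$ is a multiplier, $L=\Delta^{-1}DG(z+y)$, and $h$ equals $\psi(y)/\cos^2s$ up to a negligible term.

Extend $V$ and $A$ to $\C^{n+1}$ by $Vz=z$ and $Az=0$. We claim that
\begin{equation}\label{eq:pert}
\|U(L-A)V\|\le Cc\,\eta/\chi .
\end{equation}
On $z^\perp$ this follows from (c), because $\tau\le\varrho$ and $\sqrt{kK}\varrho\le c\eta/\chi$. The perturbation contributes a negligible term, by Cauchy's estimate on $\Omega$. On $z$, Euler's formula gives $Lz=\Delta G(z+y)-Ly$. Since $\|UAV\|\le\eta$, we have $\|ULy\|\le2\eta\varrho\le2c\eta/\chi$. This proves~\eqref{eq:pert}, which also holds for $L'$.

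In the unknowns $(V^{-1}v,U^{-1}\xi)$, the system~\eqref{eq:kkt} has right-hand side $(0,-Uh)$ and matrix
\[
M=\begin{pmatrix}(\eta/\chi)V^2&(UL'V)^*\\ ULV&0\end{pmatrix}.
\]
Suppose first that $L=L'=A$. In bases of singular vectors, $M$ splits into scalar blocks $\eta/\chi$ and blocks
\[
\eta\begin{pmatrix}\chi^{-1}\cos\vartheta&\sin\vartheta\\ \sin\vartheta&0\end{pmatrix},\qquad\tan\vartheta=\sigma/\eta,
\]
one for each singular value $\sigma$ of $A$. By (b), $\sin\vartheta\ge1/\chi$, so $\|M^{-1}\|\le2\chi/\eta$. In general, \eqref{eq:pert} gives $\|M^{-1}\|\le4\chi/\eta$ if $c$ is small. In particular $LL'^*$ is invertible. By (c) and (d), $\sqrt d\,\|Uh\|\le CK\eta$. Therefore
\[
\sqrt d\,\|V^{-1}v\|\le C\chi K,\qquad\|\xi\|=\Os(1).
\]
Next, $L'(z+y')$ is negligible by Euler's formula, and hence so is $\langle v,z+y'\rangle$ by~\eqref{eq:kkt}. So $v_0=\langle v,z\rangle$ satisfies $|v_0|\le C\chi K\varrho/d$. From
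\[
\dot\alpha=\alpha v_0,\qquad\dot u=\sqrt d\,V^{-1}(v-v_0z)-v_0u,
\]
we get $\|\dot u\|\le C\chi K$ and $|\dot\alpha/\alpha|\le C\chi K/d$.

The initial values of $u$ and $\log\alpha$ are negligible. Integrating along rays of length at most $\tau$ gives $\|u\|\le Cc\varrho$ and $|\log\alpha|\le Cc/d$. For small $c$ this improves~\eqref{eq:region} by a factor $2$. So the solution cannot leave the region. It is holomorphic on $|s|\le\tau$, $|\theta|\le R$, and bounded there by $6$.

For real $s$ and $\theta=0$, we have $\sigma_{\min}(L)\ge\sigma_{\min}(ULV)\ge\eta/(2\chi)$. This completes (i). For $s\le\tau/2$, Cauchy's estimates bound the Taylor remainder by $6\cdot2^{-p}\le6\lambda^2$. The Schwarz lemma gives $\|x(s,1)-x(s,0)\|\le12/R=\Os(\varepsilon)$. This proves (ii).
\end{proof}

A Taylor step costs $O(p^2N)$ operations. Indeed, a system and its Jacobian can be evaluated with $O(N)$ operations~\cite[Chapter~16]{Cond}, and $n^3\le2N$. So the field~\eqref{eq:flow} is computed by a program of length $O(N)$. We run this program on power series in the real variable $s$, with conjugation acting on the coefficients. The coefficients of $x$ up to order $j$ determine that of order $j+1$, with $O(j+1)$ work per instruction.

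\subsection{Complexity of the randomized algorithm}

Split $\{1,\dots,n+1-K\}$, which may be empty, into the maximal intervals on which both $\lfloor\log_2d_i\rfloor$ and $\lfloor\log_2(n+1-i)\rfloor$ are constant. These are the \emph{wide blocks}. There are at most $K$ of them, and a block ending at $m$ has at most $k=n+1-m$ elements. Fewer than $K$ indices remain.

An attempt starts with the empty system and a uniform point $z$. It treats the wide blocks, and then the remaining indices, in increasing order.

\medskip\noindent\textbf{Wide stage}, for a block ending at $m$.
\begin{enumerate}
\item For each $i$ in the block, append a form $g_i$ of degree $d_i$ drawn by Lemma~\ref{lem:ext}.
\item Move these $g_i$ to the $f_i$ in $\lceil\pi/\tau\rceil$ Taylor steps of equal length. After each step, replace the point by a uniform point in the projective ball of radius $\lambda^{3/2}$ around it.
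\end{enumerate}
(For a unit center $x$, such a point is $\sqrt{1-\|y\|^2}\,x+y$, with $y$ uniform in the ball of radius $\lambda^{3/2}$ of $x^\perp$.)

\medskip\noindent\textbf{Square stage}, for an index $i$.
\begin{enumerate}
\item Append a form $g_i$ of degree $d_i$ and then $n-i$ linear forms, all drawn by Lemma~\ref{lem:ext}. Only $g_i$ will move.
\item Traverse $[0,\pi/2]$ recursively. For an interval $[t,t+\delta]$, compute $\chi$ and $\tau$ at the current point. If $\delta>\tau/4$, traverse the two halves in turn. Otherwise make a Taylor step of length $\delta$, followed by one Newton iteration for $F_{t+\delta}$.
\item If $i<n$, let $x$ be the resulting unit vector and $F=F_{\pi/2}$. Draw a Gaussian $\xi\in\C^n$, move to $x+\lambda(DF(x)|_{x^\perp})^{-1}\xi$, and discard the linear forms.
\end{enumerate}

Finally, apply $K$ Newton iterations for $f$. Return the resulting unit vector $x$ if
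\begin{equation}\label{eq:test}
D^{3/2}\,\|f\|\,\big\|(Df(x)|_{x^\perp})^{-1}\diag(\sqrt{d_i})\big\|_F\;\|N_f(x)-x\|\le c_0 .
\end{equation}
For a small universal $c_0$, this inequality implies that $x$ is an approximate zero. This is the standard consequence of the $\alpha$-theorem, the higher derivative estimate and the Lipschitz property of the condition number; see~\cite[Chapters 8 and 14]{BCSS} and~\cite[Chapter~16]{Cond}.

The attempt \emph{fails}, and is stopped, in any of the following cases: a division by zero occurs; a computed $\chi$ exceeds $2P^4$; the square stages together require more than $B\sqrt nK^{5/2}/r$ steps; or~\eqref{eq:test} is false. The next attempt is then made.

\begin{proposition}\label{prop:fail}
An attempt fails with probability $O(B^{-3/2})$. This remains true if the Taylor steps, the Newton iterations within the stages and the computations of $\chi$ use forms which are within $\lambda^2$ of the true ones on the sets $\Omega$.
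\end{proposition}

\begin{proof}
We ignore the limit on the number of steps until the end. We stop the analysis at the first \emph{accident}. The first kind of accident is that some $f_i$, or some form $W$ or $g$ drawn by Lemma~\ref{lem:ext}, is not bounded. At most $P^2$ forms are involved, so this has probability $O(P^{-12})$. The other kinds are named below.

Let $g$ denote the auxiliary forms currently in use, and $F$ the current system. Say that the state is \emph{$\kappa$-dominated} if the law of $(f,g,z)$, restricted to the event that there has been no accident, is at most
\[
\kappa\,w(F,z)\,d\gamma(f,g)\,dz .
\]
The initial state is $1$-dominated. By Lemma~\ref{lem:ext}, appending a form preserves $\kappa$, and so does discarding the linear forms at the end of a stage. At that time $F$ no longer depends on the $g_i$, so they can be integrated out as well.

We show that each wide step and each square stage multiplies $\kappa$ by $1+\Os(\lambda^{1/2})$. There are $\Os(1)$ of these. So for large $a$ we have $\kappa\le2$ throughout.

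\medskip\noindent\emph{A wide step from $t$ to $t+s$.}
It is an accident if $z$ is not good. By domination and Proposition~\ref{prop:good}, this has probability $O(P^{-14})$. Now fix $(f,g)$, and let $\Phi$ be the exact flow on $\Pn$ from $t$ to $t+s$. It is injective where it is defined.

Let $z$ be good. Along its trajectory, $Jx=\Delta^2F_t(z)=\Os(\lambda)$, by Euler's formula and Lemma~\ref{lem:vol}. With~\eqref{eq:flow} and Proposition~\ref{prop:step}(i), this gives $\|x(s)\|=1+\Os(\lambda)$. It also gives
\[
\det(JJ^*)=(1+\Os(\lambda))\det(\Delta^2)\det(AA^*)
\]
at both ends. By homogeneity, the real Jacobian of $\Phi$ is that of the flow in $\C^{n+1}$ divided by $\|x(s)\|^{2n+2}$. Lemma~\ref{lem:vol} now yields
\begin{equation}\label{eq:transport}
w(F_{t+s},\Phi z)\,\operatorname{Jac}\Phi(z)=(1+\Os(\lambda))\,w(F_t,z).
\end{equation}

Put $\rho=\lambda^{3/2}$. Within distance $2\rho$ of $\Phi z$ we have $\|F_{t+s}\|=\Os(\lambda)$ and $\|(AA^*)^{-1}\|=\Os(1)$. So $\log w(F_{t+s},\cdot)$ varies there by $\Os(\rho/\lambda)=\Os(\lambda^{1/2})$. By Proposition~\ref{prop:step}(ii), the Taylor step ends within $\epsilon=\Os(\lambda^2)$ of $\Phi z$. Hence the density of the new point at $z'$ is at most
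\[
\rho^{-2n}\int_{z\text{ good},\ \operatorname{dist}(\Phi z,z')\le\rho+\epsilon}\kappa\,w(F_t,z)\,dz .
\]
By~\eqref{eq:transport}, this is at most
\[
\kappa\,(1+\Os(\lambda^{1/2}))\,(1+\epsilon/\rho)^{2n}\,w(F_{t+s},z').
\]
Since $\epsilon/\rho=\Os(\lambda^{1/2})$, the claim follows.

\medskip\noindent\emph{A square stage.}
Let $\CD=\prod_ie_i$. Suppose that a unit vector $x$ is within $\Os(\lambda^2)$ of a zero of $F$ at which $\|A^{-1}\|=\Os(1)$. Put $E=DF(x)|_{x^\perp}$. For $y\in x^\perp$ with $\|y\|=\Os(\lambda)$, we have $F(x+y)=Ey+\Os(\lambda^2)$. So in the chart $z=[x+y]$,
\begin{equation}\label{eq:chart}
w(F,z)\,dz=\frac{1+\Os(\lambda)}{\CD}\cdot\frac{|\det E|^2}{(\pi\lambda^2)^n}\,\mathrm e^{-\|Ey\|^2/\lambda^2}\,dy .
\end{equation}
The second factor is the density of $\lambda E^{-1}\xi$ for a Gaussian $\xi$.

It is an accident, of probability $O(P^{-14})$, if the initial point $z$ is not good. Otherwise (a), (b) and the Newton--Kantorovich theorem give a unique zero $\zeta_0$ of $F_0$ within $\Os(\lambda)$ of $z$, and $\|A^{-1}\|=\Os(1)$ there. Apply~\eqref{eq:chart} with $x=\zeta_0$. It shows that, given $(f,g)$, each zero is selected with probability at most $\kappa(1+\Os(\lambda))/\CD$.

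Almost surely the homotopy avoids the discriminant, and continuation $\zeta_0\mapsto\zeta_t$ is then a bijection between the sets of zeros. So for each $t$, the restricted law of $(F_t,\zeta_t,H_t)$ is at most $\kappa(1+\Os(\lambda))$ times the law in Proposition~\ref{prop:good}.

Consider the dyadic subdivision of $[0,\pi/2]$ whose mesh lies in $(P^{-10}/32,\,P^{-10}/16]$. It is an accident if $\zeta_t$ is not good at one of its points. This has probability $O(P^{-4})$. Assume that it does not occur.

Suppose that the current point is within $\Os(\lambda)$ of $\zeta_t$, at a time $t$ of the subdivision. The computed $\tau$ is then within a factor $2$ of its value $\tau_t$ at $\zeta_t$. So an interval is accepted only if $\delta\le\tau_t/2$, and it is split only if $\delta>\tau_t/8$. In particular the next time belongs to the subdivision. By Proposition~\ref{prop:step}(ii), the Taylor step ends within $\Os(\lambda)$ of $\zeta_{t+\delta}$. The Newton iteration reduces this distance to $\Os(\lambda^2)\le\lambda$, also when the forms are perturbed by $\lambda^2$. By induction the stage ends within $\Os(\lambda^2)$ of $\zeta_{\pi/2}$.

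In the last operation of the stage, we count $\|\xi\|>P$ as an accident, of probability $O(P^{-14})$. The good zeros of $F_{\pi/2}$ are at mutual distance at least $P^{-C}$, so their neighborhoods of radius $\Os(\lambda)$ are disjoint. Each is reached with probability at most $\kappa(1+\Os(\lambda))/\CD$. By~\eqref{eq:chart}, the new state is $\kappa(1+\Os(\lambda))$-dominated.

\medskip\noindent\emph{Conclusion.}
There are at most $2K\le P$ stages, and a wide stage has $O(P^{10})$ steps. So the total probability of an accident is $O(P^{-3})$.

Without accidents, the last stage ends within $\Os(\lambda^2)$ of a good zero of $f$. After $K$ Newton iterations the distance is at most $2^{-2^K}\le2^{-P^9}$. The squared Weyl norm of $f_i$ is $\binom{n+d_i}n$ times the mean of $|f_i|^2$ on the sphere. Hence $\|f\|^2\le P^2N\le P^2\,2^{P^2}$, and~\eqref{eq:test} holds.

It remains to count steps. Let $S$ be the number of steps of a square stage, set to zero if an accident occurs before it ends. Then $S$ is at most one plus the number of intervals which are split. There are $\pi/(2\delta)$ dyadic intervals of length $\delta$. By Proposition~\ref{prop:good}, each of them is split with probability at most
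\[
\Prob\{\chi^2>\tau_0/(8\delta)\}=O\big(\min(1,(\delta/\tau_0)^{7/4})\big).
\]
Minkowski's inequality gives, with a sum over the dyadic lengths,
\[
\big(\E S^{3/2}\big)^{2/3}\le1+\sum_\delta O\Big(\frac1\delta\min\big(1,(\delta/\tau_0)^{7/6}\big)\Big)=O(1/\tau_0).
\]
The total over the square stages therefore has $L^{3/2}$ norm $O(\sqrt nK^{5/2}/r)$. By Markov's inequality it exceeds its limit with probability $O(B^{-3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Take $r=1$. The output is correct by~\eqref{eq:test}. A wide stage has $O(\sqrt{n/k}\,K^{3/2})$ steps, so an attempt makes at most $O(B\sqrt nK^{5/2})$ steps in all. Each costs $O(K^2N)$, including the bisections and the perturbation. The remaining work is $O(N)$ per stage and $O(KN)$ at the end.

An attempt with budget $B\ge2$ is made only if the previous one fails, which has probability $O(B^{-3/2})$. So the algorithm halts almost surely, and its average number of steps is
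\[
\sum_{B=1,2,4,\dots}O\big(B^{-1/2}\sqrt n\log^{5/2}(nDB)\big)=O\big(\sqrt n\log^{5/2}(nD)\big).
\]
The same sum with an extra factor $N\log^2(nDB)$ bounds the average cost.
\end{proof}

\section{A Faster Algorithm for Large Degrees}\label{sec:3}

The algorithm above reads the whole input at every step, although many consecutive steps take place in a small ball. We now replace the input in such a ball by a short Taylor expansion.

\begin{theorem}[Large degrees]\label{thm:2}
There are a universal constant $C$ and a randomized algorithm, with the same guarantees of termination and correctness as in Theorem~\ref{thm:1}, whose average cost is
\[
O\big(n^{C/D}\,N\log^8(nD)\big).
\]
In particular the average cost is $O(N\log^8(nD))$ if $D\ge\log n$, and it is $N^{1+o(1)}$ as $D\to\infty$, uniformly in $n$.
\end{theorem}

\begin{proof}
We take $C=18a$. If $D<36a$, then $n^{C/D}\ge\sqrt n$ and Theorem~\ref{thm:1} applies. Assume $D\ge36a$, and put
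\[
q=\min(\lfloor D/2\rfloor,K),\qquad r=\tfrac12\lambda^{3/q}.
\]
For large $P_0$ we have $q\ge12a$, so $r\ge1/P$. If $q=K$ then $1/r=O(1)$, and otherwise $q\ge D/3$. In both cases
\begin{equation}\label{eq:r}
1/r=O(P^{9a/D})=O(n^{9a/D}B^{1/4}).
\end{equation}

Let $W$ be a bounded form of degree $e\le d$, and let $z_*$ be a unit vector. Write $W(z_*+y)=\sum_jT_j(y)$, with $T_j$ homogeneous of degree $j$. Define a form $\widetilde W$ of degree $e$ by
\[
\widetilde W\big(\alpha(z_*+y)\big)=\alpha^e\sum_{j\le q}T_j(y),\qquad y\in z_*^\perp .
\]
For $y\in z_*^\perp$ with $\|y\|\le1/\sqrt d$, we have $|W(z_*+y)|\le\frac P2(1+1/d)^{d/2}\le P$. Cauchy's estimates give $|T_j(y)|\le P(\sqrt d\,\|y\|)^j$. Hence
\begin{equation}\label{eq:trunc}
|W-\widetilde W|(z_*+y)\le2Pr^{q+1}\le P\lambda^3\qquad\text{if }\|y\|\le r/\sqrt d .
\end{equation}

We run the attempts with this value of $r$. At the start of each stage, and then every $\lceil\sqrt{n/k}\,\rceil$ steps, we take the current point as $z_*$ and recompute the truncations. We truncate the current $f_i$ and the Gaussian parts $W$ of the $g_i$. The remaining terms $\langle\cdot,z\rangle^{e-1}\ell$ and the linear forms are kept exactly. The steps use the truncated forms, and all other operations use the true ones.

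In the absence of accidents, a step moves the point by at most $2\varrho/\sqrt d\le2cr\sqrt{k/(nd)}$. So for small $c$, every set $\Omega$ met between two expansions consists of points $\alpha(z_*+y)$ with $\|y\|\le r/\sqrt d$ and $|\alpha|^d\le2$. By~\eqref{eq:trunc}, the error on $\Omega$ is at most $\lambda^2$. Proposition~\ref{prop:fail} shows that an attempt fails with probability $O(B^{-3/2})$.

An attempt makes $O(BK^{5/2}/r)$ expansions. By Lemma~\ref{lem:jet} below, each costs $O(K^2N)$. Since $2q\le D$ and $q\ge2$, the number of coefficients of the truncated forms is at most a constant times
\[
n(q+1)\binom{n+q}n\le n(q+1)N\prod_{i=1}^q\frac{q+i}{n+q+i}=O(K^3N/n).
\]
Also $N\ge\binom{n+4}4$, so $n^3+n\log D=O(KN/n)$. Gradients cost a constant times as much as values~\cite{BS}. Thus a step now costs $O(K^5N/n)$. There are $O(B\sqrt nK^{5/2}/r)$ steps, so by~\eqref{eq:r} an attempt costs
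\[
O(BK^8N/r)=O\big(B^{5/4}n^{9a/D}N\log^8(nDB)\big).
\]
Multiplying by $O(B^{-3/2})$ and summing over $B=1,2,4,\dots$ gives the stated bound. The last assertions follow from $n\le N$ and $D\le N$.
\end{proof}

\begin{lemma}\label{lem:jet}
Let $W$ be a form of degree $e$ in $X_0,\dots,X_n$, let $z\in\C^{n+1}$ and let $q\ge1$. The terms of degree at most $q$ of $Y\mapsto W(z+Y)$ can be computed with $O\big(q^2\binom{n+e}n\big)$ operations.
\end{lemma}

\begin{proof}
We use Horner's scheme. Write a form of degree $e'\ge1$ in $X_0,\dots,X_{n'}$, with $n'\ge1$, as $W'+X_{n'}W''$, where $W'$ does not involve $X_{n'}$. Expand $W'$ and $W''$ recursively. Then add $z_{n'}+Y_{n'}$ times the second expansion into the first, dropping the terms of degree above $q$. With $q'=\min(q,e'-1)$, this costs a constant times
\[
\binom{n'+1+q'}{q'}\le(q+1)\binom{n'+q'}{q'}.
\]
Put $s=e-e'$. There are at most $\binom{n-n'+s}s$ calls with parameters $(n',e')$. Vandermonde's identity gives
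\[
\sum_{n'=1}^n\binom{n-n'+s}s\binom{n'+q'}{q'}=\binom{n+\min(e,s+q+1)}n-\binom{n+s}n .
\]
The sum of these over $0\le s<e$ telescopes to at most $(q+1)\binom{n+e}n$. Finally, the recursion has $\binom{n+e}n$ leaves, each a multiple of a power of $X_0$. Each leaf costs $O(q)$, once the expansions of these powers have been tabulated with $O(eq)$ operations.
\end{proof}

\end{document}
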